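\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption*}{Standing Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Link}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\coker}{coker}
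\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}

\title[Leavitt path $*$-algebras and the determinant]{Leavitt path $*$-algebras remember the sign of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L_{2,\C}$ and $L_{2-,\C}$ are not $*$-isomorphic, even stably.
More generally, let $E$ be a finite strongly connected graph with Condition (L).
Then $\det(I-A_E)$ is an invariant of the $*$-algebra $L_R(E)$ for every subring $R$ of $\C$ closed under conjugation, and for every commutative ring $R$ of characteristic $0$ with trivial involution.
This completes the classification of these $*$-algebras.
The proof first shows that any Morita equivalence of the Leavitt path algebras restricts to a Morita context between the path algebras, and then compares the determinants through a perfect complex in two variables.
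Without the involution, we show that an equivalence changing the determinant would disprove the Cartan determinant conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Can the number $\det(I-A_E)$ be read off from the Leavitt path algebra of a finite graph $E$?
Its absolute value is determined by $K_0$, so only the sign is at stake.
The standard test case consists of the graph $E_2$ and its Cuntz splice $E_{2-}$, with adjacency matrices
\[
 A_{E_2}=\begin{pmatrix}2\end{pmatrix},\qquad
 A_{E_{2-}}=\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.
\]
Here the determinants are $-1$ and $1$, and the algebras over a ring $R$ are written $L_{2,R}$ and $L_{2-,R}$.
Johansen and S{\o}rensen \cite{JS} proved that $L_{2,\Z}$ and $L_{2-,\Z}$ are not $*$-isomorphic, and left the case of fields open.
We prove the same over $\C$ with complex conjugation, and over every field of characteristic different from $2$ with trivial involution.

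The question comes from symbolic dynamics.
Infinite irreducible shifts of finite type are classified up to flow equivalence by the cokernel and the determinant of $I-A$ \cite{BF,Franks,PS}.
R{\o}rdam \cite{Rordam} showed that the Cuntz--Krieger algebra forgets the sign, and Matsumoto and Matui \cite{MM} recovered it from the algebra together with its diagonal.
For purely infinite simple Leavitt path algebras of finite graphs over a field, the cokernel and the determinant determine the Morita equivalence class \cite{ALPS}.
Whether the determinant can be omitted is the algebraic Kirchberg--Phillips question; see \cite{CH,Ruiz}.

The earlier results that preserve the sign all go through the diagonal or the grading.
Johansen and S{\o}rensen showed that over $\Z$ every projection is diagonal, so that the theorem of Matsumoto and Matui applies.
This was extended to stable isomorphisms in \cite{CRS} and to arbitrary graphs in \cite{Carlsen}.
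Steinberg \cite{Steinberg} found the exact range of the method: $*$-isomorphisms of groupoid algebras over $R\subseteq\C$ automatically preserve the diagonal precisely when all unitary matrices over $R$ are monomial.
That excludes every field, and even $\Z[1/2]$.
For diagonal preserving ring isomorphisms, see \cite{ABHS}.
On the graded side, Arnone and Corti\~nas \cite{ArnoneCortinas} ruled out unital graded maps between $L_2$ and $L_{2-}$, and Bilich and Dor-On \cite{BD} recently identified graded Morita equivalence with strong shift equivalence.

We assume nothing about the diagonal or the grading.
The main results are Theorem \ref{thm: main}, Corollary \ref{cor: classification} and Theorem \ref{thm: cartan}; they concern finite strongly connected graphs with Condition (L).
Let $R$ be any subring of $\C$ closed under conjugation, or any commutative ring of characteristic $0$ with trivial involution.
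Theorem \ref{thm: main} says that $\det(I-A_E)=\det(I-A_F)$ whenever $L_R(E)$ and $L_R(F)$ are $*$-isomorphic, or merely $*$-Morita equivalent.
Corollary \ref{cor: classification} deduces the complete classification.
In particular, the two algebras are stably $*$-isomorphic exactly when the edge shifts are flow equivalent.
So the Kirchberg--Phillips question for $*$-algebras has a negative answer.

We do not settle the question for isomorphisms that ignore the involution, but Theorem \ref{thm: cartan} reduces it to a classical conjecture.
From any Morita equivalence that changes the determinant, it constructs a finite-dimensional algebra of finite global dimension with Cartan determinant $-1$.
The Cartan determinant conjecture asserts that there is no such algebra.

Both theorems rest on Proposition \ref{prop: context}, which says that a Morita equivalence cannot move the path algebra of $E$ far from that of $F$.
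It plays the role that positivity of orbit cocycles plays in \cite{MM}.
In Section \ref{sec: complex} we use it to build a perfect complex over the plane that contains $\det(I-tA_E)$ along one line and $\det(I-uA_F)$ along another.
The construction starts from the standard complex for Hochschild homology; compare the degree by degree computation of that homology in \cite{AraCortinas}.
The algebra used in Section \ref{sec: cartan} is modelled on constructions of Auslander \cite{Auslander} and K\"onig \cite{Konig}.

\section{Preliminaries}

For a graph $E=(E^0,E^1,r,s)$ we write $A_E$ for the adjacency matrix, $E^n$ for the set of paths of length $n$, and $E^*$ for the set of all finite paths.
Our reference for basic facts is \cite{AAS}.

\begin{assumption*}
The graphs $E$ and $F$ are finite and nonempty, have no sinks or sources, are strongly connected, and satisfy Condition (L), that is, every cycle has an exit.
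Coefficient rings are commutative and unital.
\end{assumption*}

\begin{definition}
The Leavitt path algebra $L_R(E)$ is the $R$-algebra generated by orthogonal idempotents $v\in E^0$ and elements $e,e^*$, $e\in E^1$, with relations
\[
 s(e)e=e=er(e),\quad r(e)e^*=e^*=e^*s(e),\quad e^*f=\delta_{e,f}\,r(e),\quad v=\sum_{s(e)=v}ee^*.
\]
\end{definition}

\noindent It is spanned by the elements $\alpha\beta^*$ with $\alpha,\beta\in E^*$, and graded by $|\alpha|-|\beta|$.
The \emph{diagonal} is the span of the elements $\alpha\alpha^*$.
An involution $\lambda\mapsto\bar\lambda$ of $R$, possibly trivial, makes $L_R(E)$ a $*$-algebra with $(\lambda\alpha\beta^*)^*=\bar\lambda\beta\alpha^*$.

\begin{definition}\label{def: morita}
A \emph{Morita equivalence} between $L_R(E)$ and $L_R(F)$ is an $R$-algebra $\Link$ with idempotents $p,q$ such that $p\in\Link q\Link$ and $q\in\Link p\Link$, together with identifications $L_R(E)=p\Link p$ and $L_R(F)=q\Link q$.
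It is a \emph{$*$-Morita equivalence} if $\Link$ is a $*$-algebra whose involution extends those of the two corners.
\end{definition}

\noindent A $*$-isomorphism gives a $*$-Morita equivalence with $p=q=1$.
A stable $*$-isomorphism $M_\infty(L_R(E))\cong M_\infty(L_R(F))$ also gives one.
These notions are preserved by extension of scalars along homomorphisms of rings with involution.

Now let $K$ be a field.
Then $K_0(L_K(E))\cong\coker(I-A_E^{\mathsf T})$, and the unit corresponds to $(1,\dots,1)$.
Hence a Morita equivalence over $K$ forces
\begin{equation}\label{eq: abs}
 |\det(I-A_E)|=|\det(I-A_F)|.
\end{equation}

Write $L_E=L_K(E)$.
Let $S_E$, $P_E$ and $J_E$ be the spans of the vertices, of all paths, and of the paths of positive length.
Let $P_E^*$ be the span of the elements $\beta^*$, $\beta\in E^*$.
A product of subspaces means the span of the products, and $J_E^0=P_E$.
The paths form a basis of $P_E$, and the $\beta^*$ form a basis of $P_E^*$.
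Thus $P_E$ is the path algebra of $E$, so it is left and right hereditary.
We will often use that $1=\sum_{\gamma\in E^n}\gamma\gamma^*$ for all $n$, and that every $a\in L_E$ satisfies
\begin{equation}\label{eq: absorb}
 aJ_E^n\subseteq P_E\quad\text{for all large }n.
\end{equation}

\begin{lemma}\label{lem: tensor}
If $U$ is a $P_E$-submodule of a right $L_E$-module $N$, then the multiplication map $U\otimes_{P_E}L_E\to N$ is injective.
\end{lemma}
\begin{proof}
By \eqref{eq: absorb}, $\sum_i y_i\otimes a_i=\sum_{\gamma\in E^n}(\sum_i y_ia_i)\gamma\otimes\gamma^*$ for large $n$.
\end{proof}

\begin{lemma}\label{lem: derivation}
There is a derivation $\partial\colon L_E\to L_E\otimes_{S_E}L_E$ with $\partial v=0$, $\partial e=s(e)\otimes e$ and $\partial e^*=-e^*\otimes s(e)$. Moreover:
\begin{enumerate}
\item The image of $\partial a$ in $(L_E/P_E)\otimes_{S_E}L_E$ is $-\sum_{\gamma\in E^*}a\gamma\otimes\gamma^*$.
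\item With $d(a\otimes b)=a\otimes b-\sum_e ae\otimes e^*b$, the following sequence, whose second map is multiplication, is exact:
\[
 0\to L_E\otimes_{S_E}L_E\xrightarrow{\ d\ }L_E\otimes_{S_E}L_E\to L_E\to0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The Leibniz rule gives $\partial(e^*f)=0$ and $\partial(\sum_{s(e)=v}ee^*)=v\otimes v-v\otimes v=0$, so $\partial$ respects the relations.

For (1), the sum is finite by \eqref{eq: absorb}, and we may take $a=\alpha\beta^*$.
We have $\partial(\alpha)\beta^*\in P_E\otimes L_E$ and $\alpha\partial(\beta^*)=-\sum a\gamma\otimes\gamma^*$, where $\gamma$ runs over the initial segments of $\beta$ of length less than $|\beta|$.
Every other path $\gamma$ has $a\gamma\in P_E$.

For (2), multiplication vanishes on the image of $d$, and one checks on generators that $d\partial b=1\otimes b-b\otimes1$.
The map $h(a\otimes b)=a\,\partial b$ then satisfies $dh(a\otimes b)=a\otimes b-ab\otimes1$ and $hd=1$.
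\end{proof}

\begin{lemma}\label{lem: modules}
\begin{enumerate}
\item There is a finitely presented simple left $L_E$-module with elements $\xi_v$, $v\in E^0$, such that $a\mapsto a\xi_v$ is injective on $P_Ev$.
\item If $\xi$ is an element of a finitely presented simple left $L_E$-module, then $P_E^*\xi$ is finite-dimensional.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix a cycle $c$ with an exit $g$.
The infinite paths ending in $ccc\cdots$ form a basis of a module that is simple \cite{Chen} and finitely presented \cite{AMT}.
Let $\xi_v$ be such a path that starts at $v$ and passes through $g$.
It is not periodic, so the paths $\alpha\xi_v$ with $r(\alpha)=v$ are distinct.

(2) By a theorem of Ara and Brustenga \cite{AB}, every finitely presented left $L_E$-module of finite length has the form $L_E\otimes_{P_E^*}N_0$ with $N_0$ finite-dimensional.
For $a\in L_E$ we have $\gamma^*a\in P_E^*$ for all but finitely many paths $\gamma$.
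So $P_E^*a\otimes N_0$ is finite-dimensional.
\end{proof}

\section{Path algebras under Morita equivalence}\label{sec: context}

Fix a field $K$ and a Morita equivalence between $L_E$ and $L_F$; no involution is needed in this section.
Put $M=p\Link q$ and $M'=q\Link p$.
These bimodules are finitely generated and projective on both sides, and multiplication gives $M\otimes_{L_F}M'\cong L_E$ and $M'\otimes_{L_E}M\cong L_F$.
Each statement below has a counterpart with $E$ and $F$ exchanged.

\begin{lemma}\label{lem: intersection}
If $W\subseteq M$ and $W'\subseteq M'$ are finite-dimensional subspaces, then $W'P_EW\cap P_F^*$ is finite-dimensional.
\end{lemma}
\begin{proof}
Write $q=\sum_jx_j'x_j$ with $x_j\in M$ and $x_j'\in M'$, and choose $n$ with $Wx_j'J_E^n\subseteq P_E$ for all $j$.
For $a\in L_F$ and $\gamma\in E^n$ put $a_{ij\gamma}=x_iax_j'\gamma\in L_E$.
These elements determine $a$, because $a=\sum x_i'a_{ij\gamma}\gamma^*x_j$.
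Let $N$ be the $L_E$-module of Lemma \ref{lem: modules}(1) and put
\[
 \Phi(a)=\big(a_{ij\gamma}\,\xi_{r(\gamma)}\big)_{i,j,\gamma}.
\]
If $a\in W'P_EW$, then $a_{ij\gamma}\in x_iW'P_E$, and this space has finite-dimensional image in $L_E/P_E$ by \eqref{eq: absorb}.
So all $a_{ij\gamma}$ lie in $P_E$ when $a$ belongs to a certain subspace of finite codimension in $W'P_EW$.
On that subspace $\Phi$ is injective.

On the other hand, $\Phi(a)$ depends linearly on the elements $a(x_j'\otimes\gamma\xi_{r(\gamma)})$ of $M'\otimes_{L_E}N$, which is a finitely presented simple $L_F$-module.
So $\Phi(P_F^*)$ is finite-dimensional by Lemma \ref{lem: modules}(2), and the lemma follows.
\end{proof}

The next lemma makes \eqref{eq: absorb} uniform over all paths of the other graph.

\begin{lemma}\label{lem: bounded}
If $W\subseteq M$ and $W'\subseteq M'$ are finite-dimensional subspaces, then $W'P_EWJ_F^n\subseteq P_F$ for all large $n$.
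\end{lemma}
\begin{proof}
Fix $m\in W$ and $m'\in W'$, and write $p=\sum_jx_jx_j'$ with $x_j\in M$ and $x_j'\in M'$.
For a path $\alpha=e_1\cdots e_k$ in $E$, the element $a=m'\alpha m$ equals
\[
 \sum_{j_0,\dots,j_k}(m'x_{j_0})(x_{j_0}'e_1x_{j_1})\cdots(x_{j_{k-1}}'e_kx_{j_k})(x_{j_k}'m).
\]
The bracketed factors belong to a finite subset of $L_F$ that does not depend on $\alpha$.
Choose a finite-dimensional left $S_F$-submodule $U\subseteq L_F$ such that the derivation $\partial$ of $L_F$ maps this set into $L_F\otimes U$.
Apply the Leibniz rule and sum over the indices to the right of the differentiated factor.
This gives
\[
 \partial a\in L_F\otimes_{S_F}H,\qquad\text{where }H=U+\sum_jUx_j'P_Em.
\]
By Lemma \ref{lem: intersection} there is an $n$, independent of $\alpha$, such that $H\cap P_F^*$ lies in the span of the $\gamma^*$ with $|\gamma|<n$.
Since $S_F$ is semisimple, Lemma \ref{lem: derivation}(1) yields
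\[
 \sum_{\gamma\in F^*}a\gamma\otimes\gamma^*\in(L_F/P_F)\otimes_{S_F}(H\cap P_F^*).
\]
Therefore $a\gamma\in P_F$ whenever $|\gamma|\ge n$.
The finitely many paths $\alpha$ of length $0$ are covered by \eqref{eq: absorb}.
Finally, let $m$ and $m'$ run through bases of $W$ and $W'$.
\end{proof}

\begin{proposition}\label{prop: context}
Choose finite-dimensional $W\subseteq M$ and $W'\subseteq M'$ with $p\in WW'$ and $q\in W'W$.
For all large $n$, the $P_E$-$P_F$-bimodule $Y=P_EWJ_F^n$ and the $P_F$-$P_E$-bimodule $Y'=P_FW'J_E^n$ have the following properties and their counterparts.
\begin{enumerate}
\item $J_E^k\subseteq YY'\subseteq J_E$ for large $k$.
\item For each $m\in M$ we have $mJ_F^k\subseteq J_EY$ for large $k$.
\item $Y$ is finitely generated and projective on both sides.
\item If $U\subseteq Y$ is a right and $U'\subseteq M'$ is a left $P_F$-submodule, then $U\otimes_{P_F}U'\to UU'$ is bijective.
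\item The $P_F$-$P_E$-bimodule $X'=\{m'\in M'\mid m'Y\subseteq P_F\}$ contains $Y'$, is finitely generated on the left, and satisfies $p\in YX'$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem: bounded}, for large $n$ we have
\begin{equation}\label{eq: n}
 W'P_EWJ_F^{n-1}\subseteq P_F,\qquad WP_FW'J_E^{n-1}\subseteq P_E.
\end{equation}
Hence $YY'\subseteq J_E$ and $Y'Y\subseteq J_F$.
Any $m\in M$ lies in $W(W'm)$, so $mJ_F^k\subseteq Y$ for large $k$ by \eqref{eq: absorb}.
In particular $M=YL_F$, and we can write $p=\sum y_im_i'$ with $y_i\in Y$ and $m_i'\in M'$.
For large $k$ we have $m_i'J_E^k\subseteq Y'$, and then $J_E^k\subseteq YY'$.
This proves (1).
It also proves (2), since $YJ_F^k\subseteq YY'Y\subseteq J_EY$ for large $k$.

(3) We have $Y=P_EW_1P_F$ with $W_1$ finite-dimensional.
The ideal $Y'Y$ contains a power of $J_F$, so it has finite codimension and is finitely generated as a left ideal.
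Thus $P_F=U_1+Y'U_2$ with finite-dimensional $U_1\subseteq P_F$ and $U_2\subseteq Y$.
As $W_1Y'\subseteq P_E$, we get $Y=P_E(W_1U_1+U_2)$.
The same argument with the right ideal $YY'$ shows that $Y$ is finitely generated on the right.

Write $q=\sum y_i'm_i$ with $y_i'\in Y'$ and $m_i\in M$.
Then $y\mapsto(yy_i')_i$ embeds $Y$ in a free left $P_E$-module.
By \eqref{eq: n}, left multiplication by a basis of $W'$ embeds $Y$ in a free right $P_F$-module.
Both rings are hereditary, so $Y$ is projective on both sides.

(4) The module $U$ is projective, so $U\otimes_{P_F}U'$ embeds in $U\otimes_{P_F}M'$.
By Lemma \ref{lem: tensor} and flatness of $M'$ over $L_F$, this embeds in $M\otimes_{L_F}M'=L_E$.

(5) Let $(y_i,\theta_i)$ be a finite dual basis of the right $P_F$-module $Y$.
Since $Y\otimes_{P_F}L_F\cong M$, each $\theta_i$ extends to an $L_F$-linear map $M\to L_F$.
Such a map is left multiplication by some $x_i'\in M'$, and here $x_i'\in X'$.
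We obtain $p=\sum y_ix_i'$, and every $m'\in X'$ equals $\sum(m'y_i)x_i'$.
\end{proof}

\section{A perfect complex in two variables}\label{sec: complex}

In this section $K$ is a field with involution, and we fix a $*$-Morita equivalence between $L_E$ and $L_F$.
We keep the notation of Section \ref{sec: context}; now $M^*=M'$.

\subsection{The complex}

For an $S_E$-bimodule $U$ put $U^\natural=\bigoplus_vvUv$, and similarly for $F$.
For an $S_E$-$S_F$-bimodule $U$ and an $S_F$-$S_E$-bimodule $U'$ put
\[
 U\odot U'=\bigoplus_{v\in E^0,\,w\in F^0}vUw\otimes_KwU'v=(U\otimes_{S_F}U')^\natural.
\]
On $V=M\odot M'$ define $(m\otimes m')^*=m'^*\otimes m^*$ and
\[
 T_E(m\otimes m')=\sum_{e\in E^1}e^*m\otimes m'e,\qquad
 T_F(m\otimes m')=\sum_{f\in F^1}mf\otimes f^*m'.
\]
These three maps commute.
Flipping the tensor factors exchanges the roles of $E$ and $F$.

Let $\cH$ be the total complex of the double complex with $V[t,u]$ in each bidegree $(i,j)\in\{0,1\}^2$, where $1-tT_E$ lowers $i$ and $(-1)^i(1-uT_F)$ lowers $j$.
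The involution acts on $\cH$, fixing $t$ and $u$.
Subspaces $V_{ij}\subseteq V$ span a subcomplex if $1$ and $T_E$ map $V_{1j}$ into $V_{0j}$, and $1$ and $T_F$ map $V_{i1}$ into $V_{i0}$.
For $i,j\in\{0,1\}$ put
\[
 Y_i=J_E^iY,\qquad Y_j'=J_F^jY',\qquad Z_j=(Y_j')^*\subseteq M,\qquad Z_i'=Y_i^*\subseteq M'.
\]
Then $Y_i$ is a right $P_F$-module with $e^*Y_1\subseteq Y_0$, and $Y_j'$ is a right $P_E$-module with $f^*Y_1'\subseteq Y_0'$.
Hence the spaces $Y_i\odot Y_j'$ span a subcomplex $\cH^+$.
Its image under the involution is the subcomplex $\cH^-$ spanned by the $Z_j\odot Z_i'$.
Using the sum of the inclusions, define
\[
 \cC=\cone(\cH^+\oplus\cH^-\to\cH).
\]

All complexes in this section are bounded complexes of free modules, so quasi-isomorphisms survive specialization of the variables.
Over a polynomial ring over $K$, such a complex is \emph{perfect}, that is, homotopy equivalent to a bounded complex of finitely generated projective modules, exactly when its homology is finitely generated.

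\begin{proposition}\label{prop: perfect}
The complex $\cC$ is perfect over $K[t,u]$.
\end{proposition}
\begin{proof}
Put $Q=P_E^*Y_0+Z_0P_F$ and $Q'=Q^*$.
We first claim that
\begin{equation}\label{eq: fredholm}
 \dim(Y_i\cap Z_j)<\infty,\qquad\dim Q/(Y_i+Z_j)<\infty.
\end{equation}
Write $Y_0=P_EU_1$ and $Z_0=U_2P_F^*$ with $U_1,U_2$ finite-dimensional.
The spaces $Y_0/Y_1$ and $Z_0/Z_1$ are finite-dimensional, so it suffices to treat $i=j=0$.
Write $p=\sum y_km_k'$ with $y_k\in Y$ and $m_k'\in M'$.
The map $m\mapsto(y_k^*m)_k$ is injective on $M$.
Its components send $Y_0\cap Z_0$ into $y_k^*P_EU_1\cap P_F^*$, because $y_k^*Z_0=(Y'y_k)^*$.
So the first assertion follows from Lemma \ref{lem: intersection}.
Since $P_E^*P_E=P_E+P_E^*$, and likewise for $F$, we have
\[
 Q=Y_0+Z_0+P_E^*U_1+U_2P_F.
\]
The second assertion now follows from Proposition \ref{prop: context}(2) and the adjoint of its counterpart.
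Taking adjoints gives \eqref{eq: fredholm} for $Y_j',Z_i'\subseteq Q'$ as well.

The space $Q$ is a $P_E^*$-$P_F$-bimodule, so $Q\odot Q'$ is invariant under $T_E$ and $T_F$.
Placed in every bidegree, it spans a subcomplex $\cQ$.
By Proposition \ref{prop: context}(2), for each $x\in V$ and all large $k$,
\begin{equation}\label{eq: nilpotent}
 T_E^kx\in Z_1\odot Y_1',\qquad T_F^kx\in Y_1\odot Z_1'.
\end{equation}
In particular $T_E$ is locally nilpotent on $V/(Q\odot Q')$.
So $1-tT_E$ is bijective in $\cH/\cQ$, and $\cQ\to\cH$ is a quasi-isomorphism.

Let $\cG_1$ and $\cG_2$ be the quotient complexes of $\cQ$ given in bidegree $(i,j)$ by
\[
 (Q/Z_j)\odot(Q'/Y_j')\qquad\text{and}\qquad(Q/Y_i)\odot(Q'/Z_i').
\]
The first space does not depend on $i$, and $T_E$ is locally nilpotent on it by \eqref{eq: nilpotent}.
Hence $\cG_1$ is acyclic, and in the same way so is $\cG_2$.
The composite in
\begin{equation}\label{eq: monad}
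 0\to\cH^+\oplus\cH^-\to\cQ\to\cG_1\oplus\cG_2\to0
\end{equation}
is zero, so the total complex of \eqref{eq: monad} is quasi-isomorphic to $\cC$.

In a fixed bidegree $(i,j)$, the sequence \eqref{eq: monad} comes from a complex of vector spaces by tensoring with $K[t,u]$.
Choose a basis of each $vQw$ that contains bases of $vY_iw$ and $vZ_jw$, and do the same for $wQ'v$.
The complex of vector spaces splits into finite-dimensional summands indexed by pairs $(b,b')$ of basis vectors.
Suppose that $b\in Y_i$ and $b\notin Z_j$.
The summand is then $K\xrightarrow{1}K\to0$ if $b'\in Y_j'$, and $0\to K\xrightarrow{1}K$ otherwise, so it is exact.
By symmetry it is exact whenever $b$ lies in exactly one of $Y_i,Z_j$, or $b'$ lies in exactly one of $Y_j',Z_i'$.
By \eqref{eq: fredholm}, only finitely many pairs remain.
So \eqref{eq: monad} has finitely generated homology in each of the four bidegrees.
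As $K[t,u]$ is noetherian, its total complex has finitely generated homology.
\end{proof}

\subsection{The lines $u=1$ and $t=1$}

Define $T(a)=\sum_ee^*ae$ on $L_E^\natural$, and let $\cB_E$ be the complex
\[
 L_E^\natural[t]\xrightarrow{\ 1-tT\ }L_E^\natural[t]
\]
in degrees $1$ and $0$.
Since $T$ preserves the grading of $L_E$, this complex splits according to the sign of the degree as $\cB_E^+\oplus\cB_E^0\oplus\cB_E^-$.
Define a chain map $\pi_E\colon\cH|_{u=1}\to\cB_E$ by $m\otimes m'\mapsto mm'$ for $j=0$, and by zero for $j=1$.
It commutes with the involution.
Symmetrically, $m\otimes m'\mapsto m'm$ defines $\pi_F\colon\cH|_{t=1}\to\cB_F$, where $\cB_F$ has variable $u$.

\begin{lemma}\label{lem: line}
\begin{enumerate}
\item The map $\pi_E$ is a quasi-isomorphism, and it sends $\cH^\pm$ into $\cB_E^\pm$.
\item The subcomplexes
\[
 \cJ=\big(J_E^\natural[t]\to J_E^\natural[t]\big)\subseteq\cB_E^+,\qquad
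 \big(S_E[t]\xrightarrow{I-tA_E^{\mathsf T}}S_E[t]\big)\subseteq\cB_E^0
\]
are included by quasi-isomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
Tensor the sequence of Lemma \ref{lem: derivation}(2) for $F$ with $M$ on the left and $M'$ on the right, and apply $\natural$.
We get an exact sequence
\begin{equation}\label{eq: row}
 0\to V\xrightarrow{\ 1-T_F\ }V\to L_E^\natural\to0,
\end{equation}
so $\pi_E$ is a quasi-isomorphism.
The rest of (1) holds because $YY'\subseteq J_E$.

For (2), note that $T$ rotates closed paths and that $T(v)=\sum_{s(e)=v}r(e)$.
Also $T(e\alpha(f\beta)^*)=\delta_{e,f}\,\alpha\beta^*$ for paths $e\alpha$ and $f\beta$.
So $T$ is locally nilpotent on both quotients.
\end{proof}

Put $\cC_E^\pm=\cone(\cH^\pm|_{u=1}\to\cB_E^\pm)$, and define $\cC_F^\pm$ in the same way.
The lemma provides quasi-isomorphisms
\begin{equation}\label{eq: split}
 \cC|_{u=1}\to\cC_E^+\oplus\cB_E^0\oplus\cC_E^-,\qquad
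 \cC|_{t=1}\to\cC_F^+\oplus\cB_F^0\oplus\cC_F^-.
\end{equation}
They give two decompositions of the homology of $\cC$ at the point $t=u=1$.

\begin{lemma}\label{lem: corner}
If $\det(I-A_E)$ and $\det(I-A_F)$ are nonzero in $K$, then the two decompositions coincide.
\end{lemma}
\begin{proof}
Set $t=u=1$ throughout.
By Lemma \ref{lem: line}(2), $\cB_E^0$ and $\cB_F^0$ are acyclic.
Using the involution and the symmetry between $E$ and $F$, it suffices to show that $H_*(\cC_E^+)\subseteq H_*(\cC_F^+)$ inside $H_*(\cC)$.

Let $X'$ be as in Proposition \ref{prop: context}(5).
The spaces $Y_i\odot J_F^jX'$ form a subcomplex $\cX\subseteq\cH$ containing $\cH^+$.
The map
\[
 1-T_F\colon Y_i\odot J_FX'\to Y_i\odot X'
\]
is injective by \eqref{eq: row}, and it sends $y\otimes fx'$ to $y\otimes fx'-yf\otimes x'$.
Its cokernel is therefore $(Y_i\otimes_{P_F}X')^\natural$, which is $(Y_iX')^\natural$ by Proposition \ref{prop: context}(4).
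So $\pi_E$ restricts to a quasi-isomorphism from $\cX$ onto
\[
 \cA=\big((Y_1X')^\natural\to(Y_0X')^\natural\big)\subseteq\cB_E.
\]
Since $p\in YX'$, we have $\pi_E(\cH^+)\subseteq\cJ\subseteq\cA$.

By Lemma \ref{lem: line}(2), every class in $H_*(\cC_E^+)$ is represented in $\cone(\cH^+\to\cJ)$, and hence in $\cone(\cH^+\to\cA)$.
As a class of $\cC$, it is therefore represented in the subcomplex $\cone(\cH^+\to\cX)$.
But $X'Y\subseteq P_F$, so $\pi_F(\cX)\subseteq\cB_F^+\oplus\cB_F^0$.
The class thus lies in $H_*(\cC_F^+\oplus\cB_F^0)=H_*(\cC_F^+)$.
\end{proof}

\subsection{Monodromy}

We use the determinant functor of Knudsen and Mumford \cite{KM}.
It assigns to a perfect complex $C$ over a commutative ring an invertible module $\det C$.
It is functorial for isomorphisms in the derived category and commutes with base change, and there is a natural isomorphism $\det(C\oplus C')\cong\det C\otimes\det C'$.
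Over $K[z]$, the module $\det C$ has a generator that is unique up to a constant.
Evaluating it gives a canonical isomorphism $\det C|_{z=0}\cong\det C|_{z=1}$.

\begin{definition}
A \emph{circuit} $\cL$ consists of a perfect complex on each of the four lines $t=0$, $u=1$, $t=1$ and $u=0$, together with an isomorphism in the derived category of $K$ between the two restrictions at each point where two lines meet.
Composing the resulting isomorphisms of determinants along
\[
 (0,0)\to(0,1)\to(1,1)\to(1,0)\to(0,0)
\]
gives a scalar $\mu(\cL)\in K^\times$, the \emph{monodromy} of $\cL$.
\end{definition}

\noindent Monodromy is invariant under isomorphism and multiplicative under direct sums, and a conjugate linear isomorphism conjugates it.
The restriction of a perfect complex over $K[t,u]$ has monodromy $1$, because invertible $K[t,u]$-modules are free.

\begin{theorem}\label{thm: norm}
Let $K$ be a field with involution.
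If $L_K(E)$ and $L_K(F)$ are $*$-Morita equivalent, then there is a $\lambda\in K^\times$ such that
\[
 \det(I-A_E)=\lambda\bar\lambda\,\det(I-A_F)\quad\text{in }K.
\]
If the involution of $K$ is trivial and $K$ does not have characteristic $2$, then one can take $\lambda=1$.
\end{theorem}
\begin{proof}
By \eqref{eq: abs} we may assume that both determinants are nonzero in $K$.
On the lines $t=0$ and $u=0$ the complex $\cH$ is acyclic, so there the projection
\[
 \cC\to\cH^+[1]\oplus0\oplus\cH^-[1]
\]
is a quasi-isomorphism.
Together with \eqref{eq: split}, this splits $\cC$ into three summands on each of the four lines.
The summands are perfect by Proposition \ref{prop: perfect}.

The splittings agree at $(0,0)$.
They agree at $(0,1)$ and $(1,0)$, since there the projection factors through \eqref{eq: split} summand by summand.
They agree at $(1,1)$ by Lemma \ref{lem: corner}, since a morphism in the derived category of a field is determined by its effect on homology.
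So the circuit obtained by restricting $\cC$ is isomorphic to a sum of circuits $\cL^+\oplus\cL^0\oplus\cL^-$, and
\[
 \mu(\cL^+)\,\mu(\cL^0)\,\mu(\cL^-)=1.
\]
All our maps commute with the involution, which exchanges $\cL^+$ and $\cL^-$.
Hence $\mu(\cL^-)=\overline{\mu(\cL^+)}$.

The circuit $\cL^0$ is acyclic at all four corners.
It is zero on two of the lines, and by Lemma \ref{lem: line}(2) it is given by $I-tA_E^{\mathsf T}$ and $I-uA_F^{\mathsf T}$ on the other two.
The first is traversed from $0$ to $1$ and the second from $1$ to $0$.
Therefore
\[
 \mu(\cL^0)=\left(\frac{\det(I-A_E)}{\det(I-A_F)}\right)^{\kappa},
\]
where $\kappa=\pm1$ depends only on the convention for $\det$.
The first assertion follows with $\lambda=\mu(\cL^+)^{-\kappa}$.

Now suppose that the involution of $K$ is trivial and that $2\ne0$ in $K$.
The $(-1)$-eigenspace of the involution on $\cC$ is a direct summand, so it is perfect over $K[t,u]$ and its circuit has monodromy $1$.
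The $(-1)$-eigenspace of $\cL^0$ is acyclic on every line, because the involution fixes $S_E$ and $S_F$ pointwise.
That of $\cL^+\oplus\cL^-$ is isomorphic to $\cL^+$ via $x\mapsto x-x^*$.
Hence $\mu(\cL^+)=1$.
\end{proof}

\section{Equivalences without an involution}\label{sec: cartan}

The \emph{Cartan matrix} $C_D$ of a finite-dimensional algebra $D$ records the composition multiplicities of its indecomposable projective modules.
If $D$ has finite global dimension, then $\det C_D=\pm1$ \cite{Eilenberg}.
The Cartan determinant conjecture says that the value is always $1$.
It holds, for example, in global dimension two \cite{Zacharia} and for representation-finite algebras over algebraically closed fields \cite{Enomoto}, but it is open in general; see \cite{LSZ}.

We will work with the Euler form $\chi(N,N')=\sum_i(-1)^i\dim_K\Ext^i(N,N')$.
For $D$ of finite global dimension, let $\delta(D)$ be its determinant on the Grothendieck group of finite-dimensional left $D$-modules; for $D=0$ this is $1$.
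Pairing projective modules with simple ones shows that
\begin{equation}\label{eq: euler}
 \delta(D)\det C_D>0.
\end{equation}

\begin{definition}
An idempotent $\eps$ of a unital $K$-algebra $\Gamma$ is \emph{removable} if
\begin{enumerate}[(i)]
\item $H=\eps\Gamma\eps$ is Morita equivalent to the path algebra of some finite graph $G$, which need not satisfy the Standing Assumption and may be empty,
\item $\Gamma\eps$ and $\eps\Gamma$ are finitely generated projective $H$-modules, and
\item $\Gamma\eps\otimes_H\eps\Gamma\to\Gamma$ is injective, with finite-dimensional cokernel $D=\Gamma/\Gamma\eps\Gamma$.
\end{enumerate}
Fixing the equivalence in (i), we let $\cT_\eps$ be the category of finite-dimensional left $\Gamma$-modules $N$ such that $\eps N$ corresponds to a module killed by all long paths of $G$.
\end{definition}

The next lemma is a standard computation with idempotent ideals.

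\begin{lemma}\label{lem: removable}
Let $\eps$ be removable.
Then $\Gamma$ has finite left global dimension if and only if $D$ does.
In that case the Grothendieck group of $\cT_\eps$ is free of finite rank, and the Euler form of $\Gamma$ is defined on it and has determinant $\det(I-A_G)\,\delta(D)$.
\end{lemma}
\begin{proof}
As a left module, $\Gamma\eps\Gamma$ is a summand of a finite sum of copies of $\Gamma\eps$.
So it is finitely generated and projective, and $\Hom_\Gamma(\Gamma\eps\Gamma,N)=0$ for all $D$-modules $N$.
Thus $\Ext^i_\Gamma(D,N)=0$ for $i>0$, and $\Ext_\Gamma$ agrees with $\Ext_D$ on $D$-modules.
Hence the global dimension of $D$ is at most that of $\Gamma$.

Conversely, let $D$ have finite global dimension $g$.
Then $D$-modules have projective dimension at most $g+1$ over $\Gamma$.
For any $\Gamma$-module $N$, the kernel and cokernel of $\Gamma\eps\otimes_H\eps N\to N$ are $D$-modules, and the source has projective dimension at most $1$ because $H$ is hereditary.
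So $\Gamma$ has finite global dimension.
The same argument gives each finite-dimensional $N$ a finite resolution by finitely generated projective modules, so $\chi$ is defined.

Let $\Sigma_v$, $v\in G^0$, be the simple $H$-modules attached to the vertices.
The simple objects of $\cT_\eps$ are the simple $D$-modules and, for each $v$, one module $N$ with $\eps N\cong\Sigma_v$.
Hence the simple $D$-modules and the modules $\Gamma\eps\otimes_H\Sigma_v$ form a basis of the Grothendieck group.
Since
\[
 \chi_\Gamma(\Gamma\eps\otimes_H\Sigma_v,N)=\chi_H(\Sigma_v,\eps N),
\]
the matrix of $\chi_\Gamma$ in this basis is block triangular.
One diagonal block is the Euler matrix of $D$.
The other is $(\chi_H(\Sigma_v,\Sigma_w))$, which is $I-A_G$ up to transposition.
\end{proof}

\begin{theorem}\label{thm: cartan}
Let $K$ be any field.
Suppose that $L_K(E)$ and $L_K(F)$ are Morita equivalent as rings and that $\det(I-A_E)\ne\det(I-A_F)$ in $\Z$.
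Then there is a finite-dimensional $K$-algebra $D$ of finite global dimension with $\det C_D=-1$.
\end{theorem}
\begin{proof}
We begin with three reductions.
If a vertex of $F$ has no loop, delete it and replace each path of length two through it by an edge.
This replaces $I-A_F$ by a Schur complement with the same cokernel and determinant.
By \cite[Theorem 1.25]{ALPS}, these two invariants determine the Morita equivalence class.
So we may assume that every vertex of $F$ has a loop, and then $A_F^k$ has positive entries for large $k$.

Both algebras have centre $K$.
After applying an automorphism of $K$ to the coefficients of $L_F$, we may therefore assume that the equivalence is $K$-linear, as in Definition \ref{def: morita}.

Take $Y,Y',X'$ from Proposition \ref{prop: context}.
The right module $Y$ is nonzero and projective, so $Y/YJ_F\ne0$ and
\[
 YJ_F^k/YJ_F^{k+1}\cong(Y/YJ_F)\otimes_{S_F}J_F^k/J_F^{k+1}.
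\]
After increasing $n$, we may thus assume that $(Y/YJ_F)w\ne0$ for all $w\in F^0$.
The ideal $X'Y$ of $P_F$ satisfies $Y(X'Y)=Y$, so it maps onto $P_F/J_F$.
It also contains a power of $J_F$, and hence $X'Y=P_F$.

It follows that $\Lambda=YX'$ is a unital subalgebra of $L_E$ that is Morita equivalent to $P_F$.
Write $P=P_E$ and $J=J_E$.
By Proposition \ref{prop: context}, $\Lambda$ contains $P$ and is a finitely generated left $P$-module, and there is an $\ell\ge1$ with $X'J^\ell\subseteq Y'$.
In particular $\Lambda J^\ell\subseteq J$.
Put
\[
 \Gamma_{ij}=\Lambda J^j+J^{\max(j-i,0)}\qquad(0\le i,j\le\ell).
\]
Then $\Gamma_{ij}\Gamma_{jk}\subseteq\Gamma_{ik}$, so $\Gamma=(\Gamma_{ij})$ is a subalgebra of $M_{\ell+1}(L_E)$.
Let $\eps_0,\dots,\eps_\ell$ be its diagonal matrix units.
The corners at the two ends are $\Gamma_{00}=\Lambda$ and $\Gamma_{\ell\ell}=P$.

\emph{Removing $\eps_0,\dots,\eps_\ell$ in turn.}
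The space $\Gamma_{ij}$ increases with $i$, and $\Gamma_{ik}=\Gamma_{kk}$ for $i\ge k$.
Hence the ideal $I_k$ generated by $\eps_0,\dots,\eps_k$ has entries $\Gamma_{\min(i,k),j}$.
So $I_\ell=\Gamma$, and $\Gamma/I_0$ is finite-dimensional because its entries are subquotients of $P/J^\ell$.
Put $I_{-1}=0$ and $\Gamma_{-1,j}=0$.

We claim that $\eps_k$ is removable in $\Gamma/I_{k-1}$.
The $k$th column of this algebra has the entry $H_k=\Gamma_{kk}/\Gamma_{k-1,k}$ in the rows $i\ge k$ and zero elsewhere, so it is free over $H_k$.
In position $(i,j)$ with $i\ge k$, the multiplication map in (iii) is the inclusion
\[
 \Gamma_{kj}/\Gamma_{k-1,j}\to\Gamma_{ij}/\Gamma_{k-1,j}.
\]
For $k=0$, the ring $H_0=\Lambda$ is hereditary, and the entries $\Lambda J^j$ of row $0$ are finitely generated left ideals.
For $k\ge1$, the ring $H_k$ is a quotient of $P/J$, so it is semisimple and is the path algebra of a graph without edges.
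This proves the claim.
By Lemma \ref{lem: removable} and descending induction, $\Gamma/I_0$ has finite global dimension and $\delta(\Gamma/I_0)=1$.
One more application shows that $\Gamma$ has finite global dimension and that the Euler form on $\cT_{\eps_0}$ has determinant $\det(I-A_F)$.

\emph{Removing $\eps_\ell$ alone.}
Each $\Gamma_{i\ell}$ is an ideal of $P$ containing $J^\ell$, so it is finitely generated and projective on the right.
Each $\Gamma_{\ell j}=\Lambda J^j+P$ is a finitely generated left $P$-module.
It is projective, since $a\mapsto(a\gamma)_{\gamma\in E^\ell}$ embeds it in a free module.
The map $\Gamma_{i\ell}\otimes_P\Gamma_{\ell j}\to\Gamma_{ij}$ is injective by flatness of $\Gamma_{i\ell}$ and Lemma \ref{lem: tensor}.
Its cokernel is a subquotient of $\Gamma_{\ell j}/J^\ell\Gamma_{\ell j}$, which is finite-dimensional.
So $\eps_\ell$ is removable in $\Gamma$.
By Lemma \ref{lem: removable}, $D=\Gamma/\Gamma\eps_\ell\Gamma$ has finite global dimension, and the Euler form on $\cT_{\eps_\ell}$ has determinant $\det(I-A_E)\,\delta(D)$.

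\emph{Comparison.}
The ideal $\Gamma_{\ell0}\Gamma_{0\ell}=\Lambda J^\ell$ of $P$ lies between $J^\ell$ and $J$.
The ideal $\Gamma_{0\ell}\Gamma_{\ell0}=\Lambda J^\ell\Lambda$ of $\Lambda$ corresponds to the ideal $X'J^\ell Y$ of $P_F$.
This lies between $(Y'Y)^{\ell+1}$ and $Y'Y$, and so between a power of $J_F$ and $J_F$.
For a $\Gamma$-module $N$, the product $\Gamma_{\ell0}\Gamma_{0\ell}$ acts nilpotently on $\eps_\ell N$ exactly when $\Gamma_{0\ell}\Gamma_{\ell0}$ acts nilpotently on $\eps_0N$.
Thus $\cT_{\eps_0}=\cT_{\eps_\ell}$, and
\[
 \det(I-A_F)=\det(I-A_E)\,\delta(D).
\]
By \eqref{eq: abs} and the hypothesis, $\delta(D)=-1$.
Now \eqref{eq: euler} gives $\det C_D=-1$.
\end{proof}

\section{Conclusions}

The Standing Assumption on $E$ and $F$ remains in force.

\begin{theorem}\label{thm: main}
Let $R$ be either
\begin{enumerate}[(a)]
\item a subring of $\C$ closed under complex conjugation, with that involution, or
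\item a commutative ring of characteristic $0$, with the trivial involution.
\end{enumerate}
If $L_R(E)$ and $L_R(F)$ are $*$-Morita equivalent, in particular if they are $*$-isomorphic, then
\[
 \det(I-A_E)=\det(I-A_F).
\]
\end{theorem}
\begin{proof}
In case (a), extend scalars to $\C$.
By Theorem \ref{thm: norm} the determinants differ by a positive factor, so they are equal by \eqref{eq: abs}.
In case (b), extend scalars to a residue field of the nonzero ring $R\otimes\Q$ and use the last assertion of Theorem \ref{thm: norm}.
\end{proof}

\begin{corollary}\label{cor: classification}
Let $R$ be as in Theorem \ref{thm: main}.
Conditions (1)--(3) below are equivalent, and so are conditions (4)--(6).
\begin{enumerate}
\item $L_R(E)$ and $L_R(F)$ are $*$-isomorphic.
\item $\det(I-A_E)=\det(I-A_F)$, and some isomorphism $\coker(I-A_E^{\mathsf T})\to\coker(I-A_F^{\mathsf T})$ matches the classes of $(1,\dots,1)$.
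\item There is a diagonal preserving $*$-isomorphism $L_R(E)\to L_R(F)$.
\item $L_R(E)$ and $L_R(F)$ are $*$-Morita equivalent.
\item The edge shifts of $E$ and $F$ are flow equivalent.
\item $L_R(E)$ and $L_R(F)$ are stably $*$-isomorphic.
\end{enumerate}
\end{corollary}
\begin{proof}
Clearly (3) implies (1), and (6) implies (4).
Theorem \ref{thm: main}, together with $K_0$ after extension of scalars to a field, shows that (1) implies (2).
It also shows that (4) implies (5), since the cokernel and the determinant form a complete flow invariant \cite{Franks}.

The other two implications are known.
Assume (2).
Then $C^*(E)\cong C^*(F)$ by \cite{Rordam}.
As the determinants agree, \cite[Theorem 3.6]{MM}, applied to the edge matrices, shows that the graph groupoids are isomorphic.
The $*$-algebra $L_R(E)$ is the Steinberg algebra of its graph groupoid, and the diagonal consists of the functions on the unit space \cite{ClarkSims}.
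This gives (3).
Similarly, (5) gives a diagonal preserving stable isomorphism of the $C^*$-algebras \cite[Corollary 3.8]{MM}, and hence an isomorphism of the stabilized groupoids \cite[Section 4]{CRS}.
Passing to Steinberg algebras gives (6).
\end{proof}

\begin{corollary}\label{cor: splice}
The algebras $L_{2,R}$ and $L_{2-,R}$ are neither $*$-isomorphic nor stably $*$-isomorphic in each of the following cases:
\begin{enumerate}[(a)]
\item $R$ is a subring of $\C$ closed under complex conjugation, with that involution;
\item $R$ is a commutative ring in which $2$ is not nilpotent, with the trivial involution.
\end{enumerate}
\end{corollary}
\begin{proof}
The determinants are $-1$ and $1$, so (a) follows from Theorem \ref{thm: main}.
In case (b), the ring $R[1/2]$ is nonzero, and its residue fields have characteristic different from $2$.
Extend scalars to one of them and apply Theorem \ref{thm: norm}.
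\end{proof}

We end with the cases that remain open.

\begin{remark}
Over a field of odd characteristic with trivial involution, Theorem \ref{thm: norm} gives a congruence.
By \eqref{eq: abs}, this determines the sign unless the characteristic divides $\det(I-A_E)$.
In characteristic $2$ the theorem gives no information about the sign.
\end{remark}

\begin{remark}
Suppose that the Cartan determinant conjecture holds over a field $K$.
By Theorem \ref{thm: cartan} and \cite{ALPS}, the rings $L_K(E)$ and $L_K(F)$ are then isomorphic exactly when condition (2) of Corollary \ref{cor: classification} holds, and Morita equivalent exactly when condition (5) holds.
In particular $L_{2,K}\not\cong L_{2-,K}$.
We have no unconditional proof of this.
The proof of Theorem \ref{thm: norm} needs the involution to compare $\mu(\cL^+)$ with $\mu(\cL^-)$, and we know of no substitute.
\end{remark}

\end{document}
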